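\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[breaklinks]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\vol}{\operatorname{vol}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title[Harnack inequalities of finite rank]{Harnack inequalities of finite rank\\ and gluing of heat kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the Riemannian manifolds on which, at every scale, boundedly many functions describe all non-negative solutions of the heat equation up to a bounded factor. This Harnack inequality of finite rank is invariant under quasi-isometries and survives gluing along thin interfaces. It follows from volume doubling and the Gaussian upper bound alone, without a Poincar\'e inequality. On a proper minimal submanifold of Euclidean space it holds with rank at most the density at infinity.
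\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper is about the size of the heat kernel on a manifold assembled from pieces. For $M=M_1\cup_\gamma M_2$, Mnev and Wernli \cite{MW} write the heat kernel $K(x,y|t)$ as the Dirichlet kernel of a piece plus a pairing of two ``states'' on the interface $\gamma$, one produced by $x$ and the other by $y$. Their identity is exact, but estimates are hard to extract from it. The states range over an infinite-dimensional space, and the pairing is an inverse Laplace transform or an alternating series.

Two-sided estimates usually come from Moser's parabolic Harnack inequality \cite{Mo}. Grigor'yan \cite{G91} and Saloff-Coste \cite{SC} proved that on a complete manifold it is equivalent to volume doubling together with the Poincar\'e inequality, and hence invariant under quasi-isometries. Gluing destroys it: it fails already on $\RR^3\#\RR^3$. Glued spaces have therefore been treated class by class, see \cite{GS09,GIS,DS1} for manifolds with ends and \cite{DS2} for graphs glued along infinite sets.

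We determine exactly when \emph{finitely many} states suffice to describe the heat kernel up to a bounded factor. The answer extends the Grigor'yan--Saloff-Coste theory to a class of manifolds in which one can glue. This class turns out to contain every complete doubling manifold with a Gaussian upper bound.

\subsection{Main result}
Manifolds may be weighted and incomplete, and $K$ is the minimal (Dirichlet) heat kernel. A \emph{solution} is a non-negative solution of the heat equation. If $M$ has a boundary, it is subject to the Dirichlet condition there (Section \ref{ss: solutions}).

\begin{definition}\label{def: H}
$M$ satisfies the \emph{Harnack inequality of rank $N$}, written $(\mathrm{H}_N)$, if there are constants $A,T,C\geq 2$ with the following property. For every ball $B=B(x_0,r)$ there are functions $\psi_1,\dots,\psi_N\geq0$ on $B$ such that every solution $u$ on $B(x_0,Ar)\times(0,Tr^2]$ satisfies
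\begin{equation}\label{eq: H}
u(x,t)\leq\sum_{j=1}^N a_j\psi_j(x)\leq C\,u(x,Tr^2),\qquad x\in B,\quad r^2\leq t\leq 2r^2,
\end{equation}
for some numbers $a_j=a_j(u)\geq0$.
\end{definition}

For $N=1$ and $\psi_1=1$ this is Moser's inequality. For $N=1$ and general $\psi_1$ it is a parabolic boundary Harnack principle. The error in \eqref{eq: H} is multiplicative, so the inequality also controls the arbitrarily small values that a solution takes behind a bottleneck.

\begin{thm}\label{thm: main}
Let $M$ be an arbitrary weighted Riemannian manifold.
\begin{enumerate}[(i)]
\item The following are equivalent.
\begin{enumerate}[(a)]
\item $(\mathrm H_N)$ holds for some $N$.
\item \emph{(Finite gluing formula.)} There are $N$ and $T,C\geq2$ such that for every ball $B=B(x_0,\sqrt t)$ there are functions $\phi_1,\dots,\phi_N\geq0$ on $M$ with
\begin{equation}\label{eq: F}
K(x,y|t)\leq\sum_{j=1}^N\phi_j(x)\phi_j(y)\leq C\,K(x,y|Tt),\qquad x\in B,\ y\in M.
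\end{equation}
\item For some $C$ and all $x\in M$, $t>0$,
\begin{gather}
K(x,x|t)\leq C\,K(x,x|2t),\tag{D}\label{D}\\
\int_{B(x,\sqrt t)}K(y,y|t)\,dy\leq C.\tag{Tr}\label{Tr}
\end{gather}
\item The Laplacian has the following two properties.
\begin{itemize}
\item[(W)] For each $\Lambda$ there is $n(\Lambda)$ such that the spectral subspace $[0,\Lambda/r^2]$ of the Dirichlet Laplacian of any ball of radius $r$ has dimension at most $n(\Lambda)$.
\item[(Q)] There is $\epsilon>0$ such that $\|(\Delta-\lambda)f\|\geq\epsilon\lambda\|f\|$ for all $\lambda>0$ and all \emph{non-negative} $f$ in the domain of $\Delta$.
\end{itemize}
\end{enumerate}
The least possible values of $N$ in (a) and (b) coincide. When these conditions hold, we say that $M$ has \emph{finite rank}.
\item Having finite rank is invariant under quasi-isometries.
\item Let $\gamma\subset M$ be closed, and let $M\setminus\gamma$ be the disjoint union of open sets $M_1,\dots,M_q$ of finite rank. If $\gamma$ is thin (Definition \ref{def: thin}), then $M$ has finite rank.
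\end{enumerate}
\end{thm}

In (iii) the interface need not be compact or smooth, and the volumes of the pieces need not be comparable. The second theorem concerns the two classical conditions
\begin{equation}\label{eq: VDUE}
V(x,2r)\leq C\,V(x,r),\qquad K(x,x|t)\leq \frac{C}{V(x,\sqrt t)},
\end{equation}
where $V(x,r)=\vol B(x,r)$.

\begin{thm}\label{thm: UE}
Suppose that the balls of $M$ are precompact and that \eqref{eq: VDUE} holds.
\begin{enumerate}[(i)]
\item $M$ has finite rank. In particular, its non-negative harmonic functions span a finite-dimensional space.
\item $(\mathrm H_N)$ is equivalent to the following Poincar\'e inequality. There are $A,C$ such that for every ball $B=B(x,r)$ there is a subspace $Y\subset L^2(B)$ of dimension at most $N$ with
\begin{equation}\tag{$\mathrm P_N$}\label{P}
\inf_{h\in Y}\int_B|f-h|^2\leq Cr^2\int_{B(x,Ar)}|\nabla f|^2
\end{equation}
for all locally Lipschitz $f$.
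\item Let $M^n\to\RR^m$ be a proper minimal immersion with finite density at infinity $\Theta$. Then $(\mathrm H_N)$ holds on extrinsic balls with $N=\lfloor\Theta\rfloor$, and the constants depend only on $n$ and $\Theta$.
\end{enumerate}
\end{thm}

\begin{remark}
The closest earlier results known to us are the following. Under \eqref{eq: VDUE}, the case $N=1$ of Theorem \ref{thm: UE}(ii) is the theorem of \cite{G91,SC}. Gyrya and Saloff-Coste \cite{GyS} proved estimates of rank one for inner uniform domains. For harmonic functions in John domains, comparisons involving finitely many reference points go back to Aikawa, Hirata and Lundh \cite{AHL}, see also Ancona \cite{An}. Colding and Minicozzi \cite{CM} and Li \cite{Li} used doubling and a mean value inequality to bound the dimension of spaces of harmonic functions of polynomial growth. No growth condition is imposed in Theorem \ref{thm: UE}(i). Bombieri and Giusti \cite{BG} proved the ordinary elliptic Harnack inequality on area-minimizing boundaries. That inequality is false on general minimal submanifolds, and Theorem \ref{thm: UE}(iii) is its replacement.

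Our results are estimates rather than identities. We neither use nor address the conjecture of \cite{MW} on Dirichlet-to-Neumann operators.
\end{remark}

\subsection{Plan of the paper}
Section \ref{sec: prelim} collects standard tools. In Section \ref{sec: Q} we study condition (Q) and prove that it is invariant under quasi-isometries.

Section \ref{sec: main} is the core of the paper. We cover a ball by boundedly many ``cells'', on each of which the heat kernel is comparable to a product. A Brownian path that crosses more shells than there are cells must visit some cell twice, and we cut it open between the two visits. This gives parts (i) and (ii) of Theorem \ref{thm: main}.

Section \ref{sec: UE} treats manifolds satisfying \eqref{eq: VDUE}. Section \ref{sec: gluing} contains two gluing theorems and a result on cutting out domains. Examples, including minimal submanifolds, are in Section \ref{sec: examples}. Two technical proofs are deferred to the appendices.

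\subsection{Conventions}
$M$ is a smooth Riemannian manifold with a measure $dx$ of smooth positive density. It need not be complete or connected. A manifold with Dirichlet boundary is replaced by its interior.

The Laplacian $\Delta\geq0$ is the operator of the form $\EE(f)=\int|\nabla f|^2$ on $H^1_0(M)$. We write $P_t=e^{-t\Delta}$, and $\|\cdot\|$ for the $L^2$ norm. A superscript $U$ refers to the Dirichlet problem on an open set $U$, with kernels extended by zero.

Balls are taken with respect to a fixed finite pseudo-metric $d$ which does not exceed the Riemannian distance, so that $|\nabla d(x,\cdot)|\leq1$. The main cases are the Riemannian distance itself and the extrinsic distance on a submanifold. For a ball $B$, we denote by $AB$ the concentric ball of $A$ times the radius. Two structures on $M$ are \emph{quasi-isometric} if their metrics, measures and pseudo-metrics agree up to bounded factors.

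The constants $c,C,\nu$ are positive, may change from line to line, and depend only on the constants in the hypotheses. All hypotheses are invariant under rescaling of the metric and of $d$, so \emph{in proofs we take balls of radius $1$}. We put
\[
k(z)=K(z,z|1)^{1/2}.
\]

\section{Preliminaries}\label{sec: prelim}
\subsection{Solutions and Brownian motion}\label{ss: solutions}
Let $X$ be the diffusion generated by $-\Delta$ and let $\zeta$ be its lifetime. Functions of $X_s$ are set to zero for $s\geq\zeta$. Let $u\geq0$ be a smooth function with $\partial_tu+\Delta u=0$ on $U\times(a,b]$. Then $u(X_s,t-s)$, killed on leaving $U$, is a supermartingale. In particular
\begin{equation}\label{eq: super}
P^U_s[u(\cdot,t-s)]\leq u(\cdot,t).
\end{equation}
We call $u$ a \emph{solution} if moreover
\begin{equation}\label{eq: mart}
u(x,t)=\Ex_x\,u(X_\tau,t-\tau)
\end{equation}
whenever $B(x,2r)\subset U$ and $\tau$ is the minimum of the exit time from $B(x,r)$ and a number $s<t-a$.

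If balls are precompact, \eqref{eq: mart} is automatic. In general it expresses the Dirichlet condition.\footnote{For instance, in a Euclidean domain it holds for bounded $u$ tending to zero at the boundary of the domain.} By the strong Markov property, $K(\cdot,y|\cdot)$ is a solution on $M\times(0,\infty)$.

\subsection{From the diagonal to Gaussian bounds}
We use the following case of a theorem of Grigor'yan (\cite{G97}, see also \cite[Chapter 15]{G09}). It holds on any weighted manifold. If $K(z,z|t)\leq1/F(t)$ for all $t>0$, where $F$ is non-decreasing and $F(2t)\leq C_0F(t)$, then
\begin{equation}\label{eq: Gri}
\int_MK(z,y|t)^2\,e^{d(z,y)^2/4t}\,dy\leq\frac{C}{F(t)},\qquad C=C(C_0).
\end{equation}
Under \eqref{D} we may take $F(t)=1/K(z,z|t)$, and we have $K(z,z|s)\leq C(1+s^{-\nu})k(z)^2$. Using the semigroup property and the Cauchy--Schwarz inequality for the second line, we get
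\begin{align}
\int_{d(z,y)\geq R}K(z,y|s)^2\,dy&\leq C(1+s^{-\nu})\,e^{-R^2/4s}\,k(z)^2,\label{eq: tail}\\
K(z,z'|s)&\leq C(1+s^{-\nu})\,e^{-d(z,z')^2/8s}\,k(z)k(z').\label{eq: gauss}
\end{align}

\begin{lemma}\label{lem: loc}
Assume \eqref{D}. For any $L\geq1$ and $\eta>0$ there is $A\geq L$ such that, for $U=B(x,A)$,
\[
K(z,z'|s)-K^U(z,z'|s)\leq\eta\,k(z)k(z'),\qquad z,z'\in B(x,L),\quad 1\leq s\leq L.
\]
\end{lemma}
The proof is in Appendix \ref{app: loc}.

\subsection{Logarithmic cut-offs}
Let $F>0$ be smooth with $\Delta F\geq-F$. For $\varphi\in C_c^\infty(M)$, integration by parts gives
\[
\int\frac{\Delta F}{F}\varphi^2=\int\big(2\varphi\,\nabla\varphi\cdot\nabla\log F-\varphi^2|\nabla\log F|^2\big).
\]
Two classical inequalities follow:
\begin{equation}\label{eq: hardy}
\int\frac{\Delta F}{F}\varphi^2\leq\EE(\varphi),\qquad
\int\varphi^2|\nabla\log F|^2\leq4\EE(\varphi)+2\|\varphi\|^2.
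\end{equation}
By Fatou's lemma they extend to $\varphi\in H^1_0(M)$. For $\ell\geq1$, let $\Phi_\ell$ be the function equal to $1$ on $(-\infty,\ell]$, equal to $0$ on $[2\ell,\infty]$, and linear in between.

\section{A condition on the spectrum of the Laplacian}\label{sec: Q}
Condition (Q) excludes non-negative approximate eigenfunctions with positive eigenvalue. Such a function would describe a region whose heat is lost exponentially fast. The condition involves the operator $\Delta$ and not only its form, so its invariance under quasi-isometries needs an argument.

\begin{proposition}\label{prop: Q}
The following are equivalent.
\begin{enumerate}[(1)]
\item Condition \textup{(Q)}.
\item $\|P_tf\|\leq C\|P_{2t}f\|$ for all $t>0$ and $0\leq f\in L^2$.
\item $\|P_{T/\lambda}f\|\geq cT^{-\nu}\|f\|$ whenever $T\geq2$, $\lambda>0$, $0\leq f\in H^1_0$ and $\EE(f)\leq2\lambda\|f\|^2$.
\end{enumerate}
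These conditions imply \eqref{D}, and they are invariant under quasi-isometries.
\end{proposition}

\begin{proof}
(1)$\Rightarrow$(2). Let $f\neq0$, $f_t=P_tf$ and $\lambda(t)=\EE(f_t)/\|f_t\|^2$. The usual log-convexity computation gives
\[
\frac{d}{dt}\log\|f_t\|=-\lambda,\qquad
\frac{d\lambda}{dt}=-\frac{2\|(\Delta-\lambda)f_t\|^2}{\|f_t\|^2}\leq-2\epsilon^2\lambda^2 .
\]
Hence $\lambda(t)\leq1/(2\epsilon^2t)$, and (2) follows by integration. Taking $f=K(x,\cdot|s)$ in (2) and letting $s\to0$ gives \eqref{D}.

(2)$\Rightarrow$(3). Jensen's inequality for the spectral measure gives
\begin{equation}\label{eq: jensen}
\|P_tf\|\geq e^{-t\EE(f)/\|f\|^2}\|f\|.
\end{equation}
Apply this with $t=1/\lambda$ and iterate (2).

It remains to show that (3) for a quasi-isometric structure, denoted by primes, implies (1) for the original structure. This gives both (3)$\Rightarrow$(1) and the invariance. After rescaling, suppose that
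\[
f\geq0,\qquad\|f\|=1,\qquad\|(\Delta-1)f\|<\epsilon\leq1 .
\]
We must bound $\epsilon$ from below. We may assume that $f$ is smooth and positive: replace it by a normalization of $P_\eta f+\eta P_1f_0$, with $0<f_0\in L^2$ and $\eta$ small. Put $g_t=P'_tf$. Since $\EE(f)\leq2$, condition (3) gives
\begin{equation}\label{eq: low}
\|g_T\|\geq cT^{-\nu},\qquad T\geq2.
\end{equation}

Fix $T\geq2$ and $\ell\geq1$, and define
\[
F=2(1+\Delta)^{-1}f,\qquad G=\Big(\int_0^Tg_t^2\,dt\Big)^{1/2},\qquad\theta=\Phi_\ell\big(\log(G/F)\big).
\]
The function $F$ is smooth and positive, with $\Delta F=2f-F$ and $\|F-f\|\leq\epsilon$. The function $G$ is the norm of an $L^2(0,T)$-valued $H^1_0$ function. So $G\in H^1_0$, with $\|G\|^2\leq CT$ and $\EE(G)\leq\int_0^T\EE(g_t)\,dt\leq C$. By the second inequality in \eqref{eq: hardy},
\begin{equation}\label{eq: theta}
\int_0^T\!\!\int g_t^2|\nabla\theta|^2=\int G^2|\nabla\theta|^2\leq\frac{2}{\ell^2}\Big(\EE(G)+\int G^2|\nabla\log F|^2\Big)\leq\frac{CT}{\ell^2}.
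\end{equation}

Let $\chi$ be $\theta$ or $1-\theta$. For almost every $t$, the functions $\chi g_t$ and $\chi^2g_t$ have finite energy and lie between $0$ and $g_t$, so they belong to $H^1_0$. Testing the equation for $g_t$ with $\chi^2g_t$ gives
\begin{equation}\label{eq: energy}
\frac{d}{dt}\big(\|\chi g_t\|'\big)^2\leq-2\EE'(\chi g_t)+C\int g_t^2|\nabla\theta|^2 .
\end{equation}

Take first $\chi=1-\theta$. Since $(1-\theta)F\leq e^{-\ell}G$, we have $\|(1-\theta)f\|\leq\epsilon+Ce^{-\ell}\sqrt T$. Therefore
\[
\|(1-\theta)g_T\|^2\leq C(\epsilon^2+T\ell^{-2}).
\]
Take next $\chi=\theta$. The first inequality in \eqref{eq: hardy} gives
\[
\EE(\theta g_t)\geq\|\theta g_t\|^2-2\int\frac{|F-f|}{F}\,\theta^2g_t^2 .
\]
Since $\theta G\leq e^{2\ell}F$, the last integral, integrated over $0\leq t\leq T$, is at most $e^{2\ell}\epsilon\|G\|$. By \eqref{eq: theta}, \eqref{eq: energy} and Gronwall's lemma,
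\[
\|\theta g_T\|^2\leq C\big(e^{-cT}+T\ell^{-2}+\epsilon e^{2\ell}T\big).
\]
Combining the two bounds with \eqref{eq: low}, we obtain
\[
T^{-2\nu}\leq C\big(e^{-cT}+T\ell^{-2}+\epsilon e^{2\ell}T\big).
\]
Choose $T$, and then $\ell$, so that the first two terms on the right contribute at most $\frac12T^{-2\nu}$. What remains is a positive lower bound for $\epsilon$.
\end{proof}

\section{The finite gluing formula}\label{sec: main}
In Sections \ref{ss: cells}--\ref{ss: fact} we assume \eqref{D} and (W).

\subsection{Cells}\label{ss: cells}
\begin{lemma}\label{lem: cells}
There are $N_0$ and $c$ such that every ball $B(x,1)$ is the union of $N_0$ open sets $E_j$ with
\[
K(z,z'|s)\geq c\,k(z)k(z'),\qquad z,z'\in E_j,\quad1\leq s\leq3.
\]
\end{lemma}

\begin{proof}
The unit vectors $\xi_z=K(z,\cdot|\frac12)/k(z)$ depend continuously on $z$, and
\[
\frac{K(z,z'|s)}{k(z)k(z')}=\langle\xi_z,P_{s-1}\xi_{z'}\rangle .
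\]
By \eqref{D}, this is at least some $c_0>0$ when $z=z'$ and $1\leq s\leq3$. So it is at least $c_0/2$ when $\|\xi_z-\xi_{z'}\|\leq c_0/2$. Put $\eta=c_0/12$. It suffices to cover $\{\xi_z:z\in B(x,1)\}$ by boundedly many open $L^2$-balls of radius $3\eta$ and to take their preimages.

By the spectral theorem and \eqref{D}, we have $\EE(\xi_z)\leq K(z,z|\frac12)/k(z)^2\leq C$. Let $\chi$ be a $1$-Lipschitz cut-off equal to $1$ on $B(x,A-2)$ and to $0$ outside $B(x,A-1)$. By \eqref{eq: tail} we can fix $A$ so that $\|\xi_z-\chi\xi_z\|\leq\eta$. The function $\chi\xi_z$ lies in $H^1_0(B(x,A))$ and has energy at most a constant $C_1$. Hence it is within $\eta$ of the unit ball of the spectral subspace $[0,C_1/\eta^2]$ of $\Delta^{B(x,A)}$. By (W) this subspace has bounded dimension, so its unit ball is covered by boundedly many open balls of radius $\eta$.
\end{proof}

\subsection{A mean value inequality}
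The usual mean value inequality bounds a solution by its average with respect to volume. In the next proposition the average is taken with respect to the heat kernel at the point itself. A region behind a bottleneck therefore counts only with the probability of reaching it.

\begin{proposition}\label{prop: mv}
There are $A_1$ and $C$ such that, for $U=B(x,A_1)$, every solution $u$ on $U\times(t-1,t]$ satisfies
\[
u(x,t)\leq C\int_UK^U(x,y|2)\,u(y,t)\,dy .
\]
\end{proposition}

\begin{proof}
Let $E_1,\dots,E_{N_0}$ be the cells of $B(x,1)$. By Lemma \ref{lem: loc} we can choose $A_1\geq3$ so that
\begin{equation}\label{eq: cellU}
K^U(z,z'|s)\geq c\,k(z)k(z'),\qquad z,z'\in E_j,\quad1\leq s\leq3.
\end{equation}
Let $Z_\sigma=(X_\sigma,\sigma)$ be the space-time process, killed when $X$ leaves $U$. Put
\[
\tilde u(z,\sigma)=u(z,t-\sigma),\qquad u_0=u(\cdot,t),\qquad\rho(z,\sigma)=\max\{d(x,z),\sigma\}.
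\]

\emph{Step 1: a cell is visited twice.} Let $\kappa=1/(2N_0+4)$. Let $T_m$ be the first time at which $\rho(Z)=m\kappa$, and put $\tau=T_{N_0+2}$, the first time at which $\rho(Z)=\frac12$. If $\tau<\zeta$, two of the points $X_{T_1},\dots,X_{T_{N_0+1}}$ lie in a common cell. By \eqref{eq: mart},
\[
u(x,t)\leq\sum_{j=1}^{N_0}\ \sum_{1\leq m<n\leq N_0+1}I_{jmn},\qquad
I_{jmn}=\Ex_x\big[\tilde u(Z_\tau);\ X_{T_m}\in E_j,\ X_{T_n}\in E_j\big].
\]
Fix $j,m,n$. It suffices to prove that $I_{jmn}\leq C\,P^U_2u_0(x)$.

\emph{Step 2: sweeping onto the second visit.} Consider the open set
\[
O=\{(z,\sigma):z\in E_j,\ |\rho(z,\sigma)-n\kappa|<\kappa/2\}.
\]
Take a Poisson process of intensity $p$ on the time axis, independent of $X$. Call one of its points a \emph{ring} if $Z\in O$ at that time. For $Z$ started at $(z,\sigma)$, let $w_p(z,\sigma)$ be the expected value of $\tilde u(Z)$ at the first ring, counted as zero if there is no ring. Optional stopping gives $w_p\leq\tilde u$.

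For $h\geq0$ put
\[
\mathcal Gh(z,\sigma)=\iint_{O\cap\{\sigma'>\sigma\}}K^U(z,z'|\sigma'-\sigma)\,h(z',\sigma')\,dz'd\sigma' .
\]
The expected sum of $h(Z)$ over all rings is $p\,\mathcal Gh$. The strong Markov property at each ring gives $p\,\mathcal G\tilde u=w_p+p\,\mathcal Gw_p$. The left side is finite by \eqref{eq: super}. Hence
\[
w_p=\mathcal Gh_p,\qquad h_p=p(\tilde u-w_p)\geq0 .
\]

A path contributing to $I_{jmn}$ spends positive time in $O$ between $T_m$ and $\tau$. Given such a path, the probability of a ring in this time interval increases to $1$ as $p\to\infty$. Stopping at the first ring after $T_m$, we obtain
\begin{equation}\label{eq: I}
I_{jmn}\leq\sup_p\ \Ex_x\big[w_p(Z_{T_m});\ X_{T_m}\in E_j\big].
\end{equation}

\emph{Step 3: replacing the path between the two visits.} Let $z\in E_j$ and $\rho(z,\sigma)=m\kappa$. If $(z',\sigma')\in O$ and $\sigma'>\sigma$, then $d(z,z')\geq\kappa/2$ or $\sigma'-\sigma\geq\kappa/2$. So \eqref{eq: gauss} and \eqref{eq: cellU} give
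\[
K^U(z,z'|\sigma'-\sigma)\leq C\,k(z)k(z')\leq C\,K^U(z,z'|2-\sigma+\sigma').
\]
Integrate against $h_p$ and use the semigroup property:
\[
w_p(z,\sigma)\leq C\,P^U_{2-\sigma}[w_p(\cdot,0)](z)\leq C\,P^U_{2-\sigma}u_0(z).
\]
The constant does not depend on $p$. By \eqref{eq: I} and the strong Markov property,
\[
I_{jmn}\leq C\,\Ex_x\big[(P^U_{2-T_m}u_0)(X_{T_m})\big]=C\,P^U_2u_0(x).\qedhere
\]
\end{proof}

\begin{remark}
Step 2 is balayage, a standard way to deduce the ordinary Harnack inequality from heat kernel bounds, see e.g.\ \cite{BBK}. That argument needs a lower bound for the kernel on the whole ball. Step 1 allows us to work with a lower bound on each cell separately.
\end{remark}

\begin{corollary}\label{cor: time}
$K(x,y|t)\leq C(s/t)^\nu K(x,y|s)$ for all $x,y\in M$ and $0<t\leq s$.
\end{corollary}
\begin{proof}
Apply Proposition \ref{prop: mv} at a scale $r\leq\sqrt t$ to $u=K(\cdot,y|\cdot)$. This gives $K(x,y|t)\leq CK(x,y|t+2r^2)$. Now iterate.
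\end{proof}

\subsection{Factorization}\label{ss: fact}
To keep track of the rank we introduce one more condition.
\begin{itemize}
\item[$(\mathrm C_N)$] There are $L\geq1$ and $c$ such that every ball of radius $r$ is the union of $N$ Borel sets, again called cells, on each of which
\[
K(z,z'|Lr^2)\geq c\,K(z,z|r^2)^{1/2}K(z',z'|r^2)^{1/2}.
\]
\end{itemize}
By Lemma \ref{lem: cells}, it holds with $N=N_0$.

\begin{proposition}\label{prop: fact}
Condition $(\mathrm C_N)$ implies \eqref{eq: H} and \eqref{eq: F} with the same $N$.
\end{proposition}

\begin{proof}
Let $B=B(x_0,1)$ and $U=(A_1+1)B$. Let $E_1,\dots,E_N$ be the cells of $U$. By \eqref{D}, Corollary \ref{cor: time} and Lemma \ref{lem: loc}, there are constants $L$ and $A$ such that, for $U'=AB\supset U$,
\begin{equation}\label{eq: cellU'}
K^{U'}(z,z'|s)\geq c\,k(z)k(z'),\qquad z,z'\in E_j,\quad L\leq s\leq L+10.
\end{equation}
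Put $T=L+10$, $\delta=2/(N+2)$ and
\[
g_j=k\,1_{E_j},\qquad\psi_j=\sum_{m=1}^NP^U_{m\delta}\,g_j .
\]

Write $K^U(x,y|2)$ as a composition of $N+2$ kernels $K^U(\cdot,\cdot|\delta)$. Two of the $N+1$ intermediate points lie in a common cell. Hence $K^U(x,y|2)$ is at most
\[
\sum_j\sum_{1\leq m<n\leq N+1}\iint_{E_j\times E_j}K^U(x,z|m\delta)\,K^U(z,z'|(n-m)\delta)\,K^U(z',y|2-n\delta)\,dz\,dz' .
\]
By \eqref{eq: gauss} the middle factor is at most $Ck(z)k(z')$, so
\begin{equation}\label{eq: up}
K^U(x,y|2)\leq C\sum_j\psi_j(x)\psi_j(y).
\end{equation}
Conversely, in each product $P^U_{m\delta}g_j(x)\,P^U_{n\delta}g_j(y)$ we can bound $k(z)k(z')$ by \eqref{eq: cellU'} at the time $s-(m+n)\delta$. This gives
\begin{equation}\label{eq: down}
\psi_j(x)\psi_j(y)\leq C\,K^{U'}(x,y|s),\qquad L+4\leq s\leq T.
\end{equation}

Let $u$ be a solution on $U'\times(0,T]$, and let $x\in B$ and $1\leq t\leq2$. Proposition \ref{prop: mv} and \eqref{eq: up} give
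\begin{equation}\label{eq: uup}
u(x,t)\leq C\sum_j\psi_j(x)\,\langle\psi_j,u(\cdot,t)\rangle .
\end{equation}
By \eqref{eq: down} with $s=T-t$ and by \eqref{eq: super}, each term of this sum is at most $Cu(x,T)$. So \eqref{eq: H} holds with $a_j=C\sup_{1\leq t\leq2}\langle\psi_j,u(\cdot,t)\rangle$. (If $\psi_j$ vanishes on $B$, take $a_j=0$.)

Now take $u=K(\cdot,y|\cdot)$ and $t=1$ in \eqref{eq: uup}. By Corollary \ref{cor: time}, both $\psi_j$ and $P_1\psi_j$ are at most $CP_3g_j$. By \eqref{eq: cellU'} with $s=T-6$, we have $P_3g_j(x)P_3g_j(y)\leq CK(x,y|T)$. So \eqref{eq: F} holds with
\begin{equation}\label{eq: phi}
\phi_j(x)=C\int_{E_j}K(x,z|3)\,k(z)\,dz .\qedhere
\end{equation}
\end{proof}

\subsection{Proof of Theorem \ref{thm: main}(i) and (ii)}\label{ss: proof}
Each of (c) and (d) implies \eqref{D} and (W). For (d) this is Proposition \ref{prop: Q}. For (c), the dimension in (W) is at most $e^\Lambda\operatorname{tr}P^B_{r^2}$, which is bounded by \eqref{Tr}.

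Next, \eqref{D} and (W) imply (a) and (b), by Lemma \ref{lem: cells} and Proposition \ref{prop: fact}. They also imply (d), because Corollary \ref{cor: time} gives condition (2) of Proposition \ref{prop: Q}.

Finally, assume (a) or (b) with some $N$, and let $B$ be a ball of radius $1$. In both cases there are non-negative functions $\psi_j,a_j$ with
\[
K(x,y|1)\leq\sum_{j=1}^N\psi_j(x)a_j(y)\leq C\,K(x,y|T),\qquad x,y\in B.
\]
Taking $x=y$ gives \eqref{D}, since $K(x,x|\cdot)$ is non-increasing. Moreover, the sets $\{\psi_ja_j\geq k^2/N\}$ cover $B$. For $z,z'$ in the $j$-th set,
\[
C^2K(z,z'|T)^2\geq\psi_j(z)a_j(z')\,\psi_j(z')a_j(z)\geq N^{-2}k(z)^2k(z')^2 .
\]
By continuity, the closures $E_j$ of these sets in $B$ satisfy $(\mathrm C_N)$. Let $f$ be the restriction of $k$ to a compact subset of $E_j$. Then
\[
c\|f\|^4\leq\langle f,P_Tf\rangle\leq\|f\|^2 .
\]
So $\int_{E_j}k^2\leq C$, and summing over $j$ gives \eqref{Tr}. This proves (c). We have also shown that on a manifold of finite rank, each of \eqref{eq: H} and \eqref{eq: F} is equivalent to $(\mathrm C_N)$ with the same $N$. Part (i) follows.

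For (ii) we use (d). Condition (W) is invariant by the min-max principle, and (Q) is invariant by Proposition \ref{prop: Q}. \qed

\subsection{Harmonic functions}
\begin{corollary}\label{cor: harm}
Suppose that $M$ has precompact balls and satisfies $(\mathrm H_N)$.
\begin{enumerate}[(i)]
\item There are $A,C$ such that for every ball $B$ there are measures $\omega_1,\dots,\omega_N$ on $AB$ with the following property. If $u,v\geq0$ are harmonic on $AB$ and $\int u\,d\omega_j\leq\int v\,d\omega_j$ for all $j$, then $u\leq Cv$ on $B$.
\item The non-negative harmonic functions on $M$ span a space of dimension at most $N$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) In the notation of Proposition \ref{prop: fact}, take $d\omega_j=g_j\,dx$. By \eqref{eq: super}, we have $\langle\psi_j,u\rangle\leq N\langle g_j,u\rangle$. By \eqref{eq: cellU'} and \eqref{eq: super}, we have $g_j\langle g_j,v\rangle\leq Cv$. Applying $\sum_mP^U_{m\delta}$ to the latter gives $\psi_j\langle g_j,v\rangle\leq Cv$. Now use \eqref{eq: uup}.

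(ii) Suppose that $u_0,\dots,u_N$ are pairwise non-proportional minimal harmonic functions. Given a ball $B$, choose for each $j$ an index $i$ maximizing $\int u_i\,d\omega_j$. Some index $l$ is not chosen, so $u_l\leq C\sum_{i\neq l}u_i$ on $B$ by (i). The same $l$ occurs for a sequence of balls exhausting $M$, so the inequality holds on $M$. By the Riesz decomposition property, $u_l$ is then a non-negative combination of the other $u_i$, which contradicts minimality. Thus there are at most $N$ minimal harmonic functions up to scale. By the Martin representation they span all non-negative ones.
\end{proof}

\section{Gaussian upper bounds and the rank}\label{sec: UE}
In this section balls are precompact and \eqref{eq: VDUE} holds. Let $B$ be a ball of radius $1$ and $V=\vol B$. The components of $M$ are complete and have polynomial volume growth, so $P_t1=1$ \cite[Chapter 11]{G09}. Apply \eqref{eq: Gri} with $F(t)=cV(z,\sqrt t)$. By the Cauchy--Schwarz inequality and doubling, there is a constant $A_2\geq1$ such that, for $z\in B$ and $B_2=A_2B$,
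\begin{equation}\label{eq: basic}
K(z,\cdot|s)\leq\frac CV\quad(s\geq1),\qquad\int_{B_2}K(z,y|s)\,dy\geq\frac34\quad(\tfrac12\leq s\leq2).
\end{equation}
As in \cite{BCF}, it follows that $k(z)^2=\|K(z,\cdot|\frac12)\|^2\geq c/V$.

Thus $K(x,x|t)$ is comparable to $1/V(x,\sqrt t)$ for all $x$ and $t$. Both \eqref{D} and \eqref{Tr} now follow from doubling. Together with Corollary \ref{cor: harm}, this proves Theorem \ref{thm: UE}(i). In this case the states \eqref{eq: phi} have a simple meaning: up to a bounded factor, $\phi_j(x)$ is $V^{-1/2}$ times the probability that Brownian motion started at $x$ is in the $j$-th cell at time $3$.

Theorem \ref{thm: UE}(ii) is part of the following proposition.

\begin{proposition}\label{prop: rank}
Conditions $(\mathrm H_N)$ and \eqref{P} are equivalent to each other and to the following.
\begin{itemize}
\item[$(\mathrm R_N)$] There are $L\geq1$ and $c$ such that among any $N+1$ points of any ball $B(x,r)$, some two satisfy $K(z,z'|Lr^2)\geq c/V(x,r)$.
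\end{itemize}
\end{proposition}
The proof is in Appendix \ref{app: rank}.

\section{Gluing and cutting}\label{sec: gluing}
\subsection{Gluing theorem I}
Here, as in \cite{MW}, the pieces carry the Dirichlet condition on the interface. They inherit the pseudo-metric $d$ from $M$.

\begin{definition}\label{def: thin}
A closed set $\gamma\subset M$ is \emph{thin} if there is a function $\omega$, with $\omega(\eta)\to0$ as $\eta\to0$, such that
\[
\int_{d(x,\gamma)<\eta r}f^2\leq\omega(\eta)\big(r^2\EE(f)+\|f\|^2\big),\qquad r>0,\quad f\in H^1_0(M).
\]
\end{definition}

\begin{remark}
Thinness can be checked piece by piece. Let $Q_s$ be a symmetric sub-Markov semigroup with form $\mathcal Q$. Then $\|f-Q_sf\|^2\leq s\mathcal Q(f)$ and $(Q_sf)^2\leq Q_s(f^2)$. So for any Borel set $S$,
\begin{equation}\label{eq: nonconc}
\int_Sf^2\leq2s\,\mathcal Q(f)+2\|Q_s1_S\|_\infty\|f\|^2 .
\end{equation}
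Apply this to the Neumann semigroups of the pieces, with $s=\eta r^2$. It shows that a null set $\gamma$ is thin under the following condition: the probability that reflected Brownian motion in a piece is within $\eta\sqrt t$ of $\gamma$ at time $t$ tends to $0$ with $\eta$, uniformly in $t$ and in the starting point.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm: main}(iii)]
The manifold $M^\circ=M\setminus\gamma$ satisfies (Q), since its Laplacian is the direct sum of those of the pieces. A ball $B$ of $M$ meets each piece in a subset of a ball of that piece with twice the radius. So the bound in (W) holds for the sets $B\setminus\gamma$.

Given $\Lambda$, choose $\eta$ with $\omega(\eta)(\Lambda+1)\leq\frac14$. Let $\chi$ be a $(2/\eta)$-Lipschitz cut-off which vanishes where $d(\cdot,\gamma)\leq\eta/2$ and equals $1$ where $d(\cdot,\gamma)\geq\eta$. If $\EE(f)\leq\Lambda\|f\|^2$, then
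\begin{equation}\label{eq: cut}
\chi f\in H^1_0(M^\circ),\qquad\|\chi f\|\geq\tfrac12\|f\|,\qquad\EE(\chi f)\leq C_\Lambda\|\chi f\|^2 .
\end{equation}
Let $B$ have radius $1$. Multiplication by $\chi$ embeds the spectral subspace $[0,\Lambda]$ of $\Delta^B$ into $H^1_0(B\setminus\gamma)$, with Rayleigh quotients at most $C_\Lambda$. By the min-max principle, $M$ satisfies (W).

Now let $f\geq0$ and $\EE(f)\leq2\|f\|^2$. By \eqref{eq: cut}, \eqref{eq: jensen} and condition (2) of Proposition \ref{prop: Q} for $M^\circ$,
\[
\|P_Tf\|\geq\|P^{M^\circ}_T(\chi f)\|\geq cT^{-\nu}\|f\|,\qquad T\geq2 .
\]
This is condition (3) of that proposition, so $M$ satisfies (Q).
\end{proof}

\subsection{Gluing theorem II}
If the pieces have comparable volumes, no condition on the interface is needed, and the rank is at most the number of pieces.

\begin{thm}\label{thm: gluing II}
Let $M$ be complete, connected, non-compact and doubling for the Riemannian distance. Let $M$ be the union of Borel sets $M_1,\dots,M_q$. Suppose that for every ball $B$ of radius $r$ centered in $M_i$ and every locally Lipschitz $f$,
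\[
\vol(M_i\cap B)\geq c\vol B,\qquad\inf_{a\in\RR}\int_{M_i\cap B}|f-a|^2\leq Cr^2\int_{AB}|\nabla f|^2 .
\]
Then $M$ satisfies $(\mathrm H_q)$, with constants independent of how the pieces are attached to each other.
\end{thm}

\begin{proof}
We first glue Faber--Krahn inequalities, in the spirit of \cite{GS16}. Let $\Omega\subset B(x,R)$ be open and non-empty. By doubling and reverse doubling, there are $C$ and $\alpha>0$ such that the radius $s=CR\,(\vol\Omega/V(x,R))^\alpha$ satisfies
\[
\vol(M_i\cap B(y,s))\geq2\vol\Omega,\qquad y\in M_i\cap B(x,R).
\]
A function $f\in C^\infty_c(\Omega)$ thus vanishes on at least half of $M_i\cap B(y,s)$, and so
\[
\int_{M_i\cap B(y,s)}f^2\leq Cs^2\int_{B(y,As)}|\nabla f|^2 .
\]
Sum over a maximal $s$-separated subset of $M_i\cap B(x,R)$, and then over $i$. The balls $B(y,As)$ have bounded overlap, so $\|f\|^2\leq Cs^2\EE(f)$. This is the relative Faber--Krahn inequality, which on a complete non-compact manifold is equivalent to \eqref{eq: VDUE} (\cite{G94}, \cite[Chapter 15]{G09}).

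Condition $(\mathrm P_q)$ holds with $Y$ spanned by the indicators of the sets $M_i\setminus\bigcup_{j<i}M_j$. Now apply Theorem \ref{thm: UE}(ii).
\end{proof}

\subsection{Cutting out a domain}
Condition (W) passes to open subsets. By Section \ref{ss: proof}, an open subset of a manifold of finite rank therefore has finite rank if and only if its Dirichlet heat kernel satisfies \eqref{D}. Here is a geometric sufficient condition.

\begin{proposition}
Let $\Omega\subsetneq\RR^n$ be open, and let $\delta$ be the distance to $\partial\Omega$. Suppose that $\Omega$ is a John domain with center at infinity: there is $J\geq1$ such that every point is the start of a unit speed curve $\sigma\colon[0,\infty)\to\Omega$ with $\delta(\sigma(l))\geq l/J$. Then $\Omega$, with the Euclidean distance, has finite rank. The constants depend only on $n$ and $J$.
\end{proposition}

\begin{proof}
We check condition (3) of Proposition \ref{prop: Q} with $\lambda=1$. Let $f\geq0$, $\|f\|=1$ and $\EE(f)\leq2$, and put $u_t=P^\Omega_tf$. Then $\|u_1\|\geq e^{-2}$ and $\EE(u_1)\leq2$.

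Every ball centered on $\partial\Omega$ contains a ball of comparable radius lying in $\Omega$. So $\partial\Omega$ is porous, and the set $S=\{z\in\Omega:\delta(z)<\eta\}$ fills at most a fraction $C(\eta/r)^\alpha$ of any Euclidean ball of radius $r$, for some $\alpha>0$. Apply \eqref{eq: nonconc} to the Euclidean semigroup with $s=\eta$. It shows that we can fix $\eta$ so that $\int_{\Omega\setminus S}u_1^2\geq c$.

Let $z\in\Omega\setminus S$ and $T\geq2$. Follow the curve from $z$ up to length $\sqrt T$ by a chain of $O(\log T)$ balls in $\Omega$, with radii comparable to $\eta+l$. Apply the interior Harnack inequality along the chain, using time steps proportional to the squared radii and adding up to $T-1$. This gives
\[
u_1(z)^2\leq CT^\nu\int_{B(z,2\sqrt T)}u_T^2 .
\]
Integration over $z\in\Omega\setminus S$ yields $\|u_T\|^2\geq cT^{-\nu-n/2}$.
\end{proof}

\section{Examples}\label{sec: examples}
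\subsection{Two copies of Euclidean space}
Let $M=\RR^n\#\RR^n$ with $n\geq3$, and let $|x|$ be one plus the distance to the neck. Let $h_\pm$ equal $1$ on the end labeled $\pm$ and $|x|^{2-n}$ elsewhere. For $|x|,|y|\leq\sqrt t$, the estimates of \cite{GS09} say that $K(x,y|t)$ is comparable to
\[
t^{-n/2}\big(h_+(x)h_+(y)+h_-(x)h_-(y)\big).
\]
This has the form \eqref{eq: F} with $N=2$.

The example also explains the shape of Definition \ref{def: H}. There is a harmonic function comparable to $h_+$, and on a central ball of radius $r$ its values cover about $\log r$ dyadic ranges. So one cannot split the ball into boundedly many sets and have the ordinary Harnack inequality on each.

\subsection{Minimal submanifolds}
We prove Theorem \ref{thm: UE}(iii). Let $d$ be the extrinsic distance and $v_n$ the volume of the unit ball of $\RR^n$. By definition, $\Theta=\lim_{r\to\infty}V(x,r)/(v_nr^n)$. The monotonicity formula and the comparison theorem of Cheng, Li and Yau \cite{CLY} give
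\[
v_nr^n\leq V(x,r)\leq\Theta v_nr^n,\qquad K(x,y|t)\leq(4\pi t)^{-n/2}e^{-d(x,y)^2/4t}.
\]
Thus \eqref{eq: VDUE} holds, and it suffices to check $(\mathrm R_N)$ for $N=\lfloor\Theta\rfloor$.

Let $z_0,\dots,z_N\in B(x,1)$. The probability densities $p_i=K(z_i,\cdot|L)$ are all bounded by
\[
\bar p=(4\pi L)^{-n/2}\exp\big(-(d(x,\cdot)-1)_+^2/4L\big).
\]
This is a non-increasing function of $d(x,\cdot)$. So $\int_M\bar p$ is at most $\Theta$ times the corresponding integral over $\RR^n$, and the latter tends to $1$ as $L\to\infty$. Since $\Theta<N+1$, we can fix $L$ so that $\int\bar p\leq N+1-c$. From
\[
\sum_ip_i\leq\bar p+\sum_{i<j}\min(p_i,p_j)
\]
we get $\int\min(p_i,p_j)\geq c$ for some pair $i<j$. Since $\bar p$ has a Gaussian tail, half of this integral comes from a ball of bounded radius. By the Cauchy--Schwarz inequality, $K(z_i,z_j|2L)=\int p_ip_j\geq c$, which is $(\mathrm R_N)$. \qed

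By Corollary \ref{cor: harm}, the non-negative harmonic functions on $M$ span a space of dimension at most $\Theta$. The rank $\lfloor\Theta\rfloor$ is optimal for a union of parallel planes. It is also optimal for the catenoid of dimension $n\geq3$, where $\Theta=2$ and the height is a bounded non-constant harmonic function.

\subsection{Two manifolds of infinite rank}
Neither half of condition (c) can be dropped. Hyperbolic space satisfies (W), and a Dirichlet strip in $\RR^2$ even satisfies \eqref{Tr}, but on both the heat kernel decays exponentially and \eqref{D} fails.

Now join infinitely many copies of $\RR^3$ in a periodic chain by necks of unit size. The three-dimensional Sobolev inequality holds on each piece without boundary conditions, hence on the whole manifold, so $K(x,x|t)\leq Ct^{-3/2}$. The matching lower bound follows from bounded geometry and the estimate of \cite{GS02} for the exterior of a compact set in $\RR^3$. So \eqref{D} holds. But a large ball centered at a neck has volume of order $r^4$, so \eqref{Tr} fails. In particular, Theorem \ref{thm: main}(iii) does not extend to infinitely many pieces.

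\appendix
\section{Proof of Lemma \ref{lem: loc}}\label{app: loc}
Let $\epsilon>0$ and $0\leq f\in C^\infty_c(B(x,L))$. By \eqref{eq: tail} and Minkowski's inequality, there is $A\geq L+3$, independent of $x$ and $f$, such that
\[
\|1_{M\setminus B(x,A-2)}P_sf\|\leq\epsilon\langle f,k\rangle,\qquad0<s\leq L.
\]
Put $w_s=P_sf-P^U_sf$, so that $0\leq w_s\leq P_sf$ and $w_0=0$. Let $\chi$ be a $1$-Lipschitz cut-off equal to $1$ on $B(x,A-2)$ and to $0$ outside $B(x,A-1)$. Then $\chi^2w_s\in H^1_0(U)$ is a test function for both heat equations, and
\[
\frac d{ds}\|\chi w_s\|^2\leq2\int w_s^2|\nabla\chi|^2\leq2\epsilon^2\langle f,k\rangle^2 .
\]
Hence $\|w_s\|\leq\epsilon'\langle f,k\rangle$, where $\epsilon'=\epsilon(1+\sqrt{2L})$. Let $f$ tend to the point mass at $z\in B(x,L)$. Fatou's lemma gives
\[
\|K(z,\cdot|s)-K^U(z,\cdot|s)\|\leq\epsilon'k(z),\qquad0<s\leq L.
\]
Finally, write $K(z,z'|s)$ and $K^U(z,z'|s)$ as scalar products of kernels at time $s/2$. For $s\geq1$ these kernels have norms at most $k(z)$ and $k(z')$. So the two scalar products differ by at most $2\epsilon'k(z)k(z')$. \qed

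\section{Proof of Proposition \ref{prop: rank}}\label{app: rank}
We keep the notation $B$, $V$, $B_2$ of Section \ref{sec: UE}. The manifold has finite rank, so Section \ref{sec: main} applies, and $(\mathrm H_N)$ is equivalent to $(\mathrm C_N)$. On any fixed multiple of $B$, the function $k^2$ is comparable to $1/V$.

\subsection*{$(\mathrm C_N)$ implies \eqref{P}}
Let $E_1,\dots,E_N$ be the cells of $B_2$. By Lemma \ref{lem: loc} and \eqref{eq: basic}, there are a constant $L$ and a fixed multiple $U$ of $B$ such that
\[
K^U(\cdot,\cdot|L)\geq c/V\ \text{ on }E_j\times E_j,\qquad P^U_11_{B_2}\geq\tfrac12\ \text{ on }B.
\]
Following Kusuoka and Stroock \cite{KS}, bound $K^U$ by the Neumann heat kernel of a smooth open set lying between $U$ and $2U$. This gives
\begin{equation}\label{eq: KS}
\iint K^U(z,y|s)\,|f(z)-f(y)|^2\,dz\,dy\leq2s\int_{2U}|\nabla f|^2 .
\end{equation}
For $z\in B$, let $j(z)$ be the least index $j$ with $P^U_11_{E_j}(z)\geq1/(2N)$. By \eqref{eq: basic}, every cell that occurs in this way has volume at least $cV$. Let $f_j$ be the mean of $f$ over such a cell. Then \eqref{eq: KS} with $s=L$ gives $\int_{E_j}|f-f_j|^2\leq C\int_{2U}|\nabla f|^2$. Also,
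\[
|f(z)-f_{j(z)}|^2\leq4N\int_{E_{j(z)}}K^U(z,y|1)\big(|f(z)-f(y)|^2+|f(y)-f_{j(z)}|^2\big)\,dy .
\]
Integrate over $z\in B$ and use \eqref{eq: KS} with $s=1$. We obtain \eqref{P}, with $Y$ the space of functions of $j(z)$.

\subsection*{\eqref{P} implies $(\mathrm R_N)$}
For $z_0,\dots,z_N\in B$ put
\[
F_i=V\int_1^\infty e^{-s}K(z_i,\cdot|s)\,ds,\qquad\theta_i=\Phi_\ell(-\log F_i).
\]
On the component of $z_i$ we have $F_i>0$ and $\Delta F_i\geq-F_i$. On the other components $\theta_i=0$. By \eqref{eq: basic}, $F_i\leq C$ and $\int_{B_2}F_i\geq cV$. So there is $c_1>0$ such that $F_i\geq c_1$ on a subset of $B_2$ of volume at least $c_1V$. For large $\ell$ it follows that $\int_{B_2}\theta_i^2\geq c_1V$. On the other hand, \eqref{eq: hardy} with a cut-off function $\varphi$ gives $\int_{AB_2}|\nabla\theta_i|^2\leq CV/\ell^2$.

Let $Y$ be the subspace given by \eqref{P} for $B_2$. There is a unit vector $\beta\in\RR^{N+1}$ such that $\sum\beta_i\theta_i$ is orthogonal to $Y$. Then
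\[
c_1V-\sum_{i\neq j}\int_{B_2}\theta_i\theta_j\leq\int_{B_2}\Big(\sum_i\beta_i\theta_i\Big)^2\leq\frac{CV}{\ell^2}.
\]
Fix $\ell$ large. Some pair $i\neq j$ has $\int\theta_i\theta_j\geq cV$. Since $\theta_i\leq e^{2\ell}F_i$, we get
\[
cV\leq\langle F_i,F_j\rangle=V^2\int_2^\infty(s-2)e^{-s}K(z_i,z_j|s)\,ds .
\]
By \eqref{eq: basic}, the range $s\geq L$ contributes at most half of the left side, for a large constant $L$. Corollary \ref{cor: time} then gives $K(z_i,z_j|L)\geq c/V$.

\subsection*{$(\mathrm R_N)$ implies $(\mathrm C_N)$}
By Lemma \ref{lem: cells}, rescaled, $B_2$ is the union of $N_0$ cells on which $K(\cdot,\cdot|L_1)\geq c/V$, where $L_1=A_2^2$. Say that $z\in B$ is \emph{attached} to a cell $E$ if $P_11_E(z)\geq1/(2N_0)$. Call a cell \emph{large} if some point is attached to it. By \eqref{eq: basic}, every point of $B$ is attached to a cell, and large cells have volume at least $cV$.

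By $(\mathrm R_N)$ there is $L_2$ such that $\sum_{i<j}K(z_i,z_j|L_2)\geq c/V$ for all $z_0,\dots,z_N\in B_2$. Average each $z_i$ over a large cell. We find a constant $c_2>0$ such that among any $N+1$ large cells there are two, $E$ and $E'$, with
\[
\iint_{E\times E'}K(z,z'|L_2)\,dz\,dz'\geq c_2V .
\]
Join two large cells by an edge when this inequality holds. The resulting graph has at most $N$ components.

For each component, take the set of points of $B$ attached to one of its cells. These Borel sets cover $B$. Two points $z,z'$ of the same set are linked by a chain of $m\leq N_0$ cells. In the semigroup identity, use time $1$ at each end of the chain, time $L_1$ inside each cell, and time $L_2$ along each edge. This gives
\[
K\big(z,z'\,|\,2+mL_1+(m-1)L_2\big)\geq\frac{1}{4N_0^2}\Big(\frac cV\Big)^m(c_2V)^{m-1}\geq\frac{c}{V}.
\]
By Corollary \ref{cor: time}, the same bound holds at the common time $2+N_0(L_1+L_2)$, with a smaller constant. This is $(\mathrm C_N)$. \qed

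\end{document}
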